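\documentclass[11pt]{amsart}
\usepackage{amssymb,microtype}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Dyn}{Dyn}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\inte}{int}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
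\numberwithin{equation}{section}

\title[Anosov Flows and Linear Representations]{Anosov Flows on Three-Manifolds\\ and Linear Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a smooth transitive Anosov flow on a closed $3$-manifold we find all linear relations between the periods and Lyapunov exponents of closed orbits and the logarithms of the moduli of eigenvalues of representations of the fundamental group. Cohomology classes aside, there are none unless a weak foliation is smooth or the flow is smoothly orbit equivalent to a Hilbert geodesic flow. In particular, no non-Fuchsian Hitchin representation in dimension at least four is realised by a smooth Anosov flow, and vortex thermostats produce no representations beyond those known from quadratic and cubic differentials.
\end{abstract}

\maketitle

\section{Introduction}

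\subsection{Background}

We ask when the closed orbits of a smooth Anosov flow in dimension three are governed by a finite-dimensional representation of the fundamental group.

The question is prompted by a construction of Mettler and Paternain \cite{MP19,MP}. Let $A$ be a holomorphic differential of rational degree $m>1$ on a closed Riemann surface $M$ of genus at least two, and let $g$ be the conformal metric which solves the vortex equation
\[
K_g=-1+(m-1)|A|_g^2 .
\]
Regard $A$ as a function on a root $SM^{1/n}$ of the unit tangent bundle and write $X,V$ for the geodesic and vertical vector fields. By \cite[Theorem B]{MP}, the \emph{vortex thermostat} generated by $X+(\Im A)V$ is Anosov. In two degrees there is a representation behind this flow. For $m=2$ it is one of the quasi-Fuchsian flows of Ghys \cite{Gh92,CP}, whose exponents are the lengths of two hyperbolic metrics. For $m=3$ it is, by \cite{La07,Lo}, a time change of the Hilbert geodesic flow of a convex projective surface, and its exponents are the eigenvalue gaps of a representation into $\mathrm{SL}(3,\R)$. At the end of \cite[\S5]{MP} it is left open whether the other degrees have anything to do with Anosov representations \cite{La06,BPS}.

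One can also start from the representation. Potrie and Sambarino \cite{PS} realised the eigenvalue gaps of Hitchin representations near the Fuchsian locus as the exponents of Anosov flows of class $C^{1+\alpha}$. In that regularity there is no rigidity at all: extending work of Cawley \cite{Ca}, Gu and Shi \cite{GS} show that the stable and unstable Jacobians can be any two H\"older potentials of pressure zero. Which representations occur for $C^\infty$ flows is not decided by the known rigidity theorems. Those of Ghys \cite{Gh93} assume that a weak foliation is smooth, and those of Benoist \cite{Be04} and of \cite[Theorem D]{PS} assume that a limit curve is smooth. The cubic thermostats with $A\neq0$ are smooth flows with neither property.

\subsection{Spectra}

Throughout, smooth means $C^\infty$, and $\phi$ is a smooth transitive Anosov flow on a closed connected $3$-manifold $N$ with fundamental group $\Gamma$. A \emph{spectrum} is a real function on the set of closed orbits, iterates included. The multipliers of a closed orbit $\gamma$ have moduli $e^{\chi^u(\gamma)}>1>e^{-\chi^s(\gamma)}$. We compare two vector spaces of spectra. The space $\Dyn(\phi)$ consists of the spectra
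\begin{equation}\label{eq:dyn}
L(\gamma)=\int_\gamma f+c_u\chi^u(\gamma)+c_s\chi^s(\gamma),\qquad f\in C^\infty(N),\quad c_u,c_s\in\R .
\end{equation}
It contains the periods of $\phi$ and of all its smooth time changes. The space $\Lin(\phi)$ consists of the finite sums
\begin{equation}\label{eq:lin}
L(\gamma)=\sum_i c_i\log r(\rho_i(\gamma)),\qquad \rho_i:\Gamma\to\mathrm{GL}(d_i,\R),\quad c_i\in\R,
\end{equation}
where $r$ is the spectral radius. Exterior powers show that it contains the logarithm of the modulus of the $k$-th eigenvalue of any real or complex representation. The $\rho_i$ are arbitrary; they need not be Anosov, discrete or faithful. Both spaces contain the space $\mathcal H$ of \emph{homological} spectra, that is, those given by classes in $H^1(N,\R)$.

\subsection{Hilbert flows}

Let $\Omega$ be a bounded strictly convex domain with $C^1$ boundary in an affine chart of $\R\mathbb P^2$. The bundle $S\Omega$ of oriented tangent lines is smoothly foliated by the lifts of the oriented chords. Suppose that a group acts freely, properly and cocompactly on the universal cover of $S\Omega$ by lifts of projective automorphisms of $\Omega$. We call $\phi$ a \emph{Hilbert flow} if a smooth diffeomorphism carries its orbits to the leaves in such a quotient.

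\subsection{Results}

\begin{mainthm}\label{thm:A}
If $\Dyn(\phi)\cap\Lin(\phi)$ contains a spectrum $L$ which is not homological, then $\phi$ has a smooth weak foliation or is a Hilbert flow. Moreover, if $L$ is written as in \eqref{eq:lin}, then the Lie algebra of the Zariski closure of the semisimplification of $\bigoplus\rho_i$ has an ideal isomorphic to $\mathfrak{sl}(2,\R)$ or $\mathfrak{sl}(3,\R)$.
\end{mainthm}

In fact we can list all relations, for every flow.

\begin{mainthm}\label{thm:B}
The space $\Dyn(\phi)\cap\Lin(\phi)$ is spanned by $\mathcal H$ together with
\begin{itemize}
\item[(i)] $\chi^u$, if the weak stable foliation is smooth or $\phi$ is a Hilbert flow;
\item[(ii)] $\chi^s$, if the weak unstable foliation is smooth or $\phi$ is a Hilbert flow.
\end{itemize}
\end{mainthm}

Thus there are at most two independent relations modulo $\mathcal H$. In view of \cite[Th\'eor\`eme 4.6]{Gh93} and \cite{CP,La07,Lo}, a flow with two of them is, up to finite covers and smooth orbit equivalence, a vortex thermostat of degree $2$ or $3$. So these two degrees are singled out among all transitive Anosov flows on $3$-manifolds.

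\begin{maincor}\label{cor:C}
\emph{(i)} If $N$ is not finitely covered by a circle bundle, for instance if $N$ is hyperbolic, then $\Dyn(\phi)\cap\Lin(\phi)=\mathcal H$.

\emph{(ii)} Let $\rho:\pi_1(M)\to\mathrm{SL}(d,\R)$, $d\geqslant4$, be a Hitchin representation which is not Fuchsian. There is no smooth Anosov flow on $SM$ for which the period, or $\chi^u$, or $\chi^s$, is a fixed linear combination of the logarithms of the moduli of the eigenvalues of $\rho$.
\end{maincor}

In particular the flows of \cite{PS} attached to such $\rho$ have no smooth models. For vortex thermostats we obtain in addition:

\begin{mainthm}\label{thm:D}
Let $A\neq0$ be a holomorphic differential of degree $m\notin\{2,3\}$ and let $\phi^\epsilon$ be the vortex thermostat of $\epsilon A$. Then $\Dyn(\phi^\epsilon)\cap\Lin(\phi^\epsilon)=\mathcal H$ for all $\epsilon$ outside a closed discrete subset of $\R$.
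\end{mainthm}

We do not prove that this subset is $\{0\}$. By Theorem~\ref{thm:B}, however, an exceptional parameter can only reproduce spectra already seen in degrees $2$ and $3$.

The proofs of Theorems~\ref{thm:A} and~\ref{thm:B} take place near one well-chosen closed orbit. We expand $L$ along orbits which stay close to it for a long time, once using \eqref{eq:dyn} and once using \eqref{eq:lin}. The leading terms show that the affine coordinate on a stable or unstable leaf is the coordinate along a simple root space. This turns the holonomy of a weak foliation into a rational function on the group. On the other hand, that holonomy is obtained by intersecting smooth plane curves, which constrains its Taylor coefficients. Only the root systems $A_1$ and $A_2$ meet the constraints.

Recovering a cross ratio from periods is an idea of Otal \cite{Ot}, and its algebraic counterpart rests on Benoist \cite{Be97}. Expansions along homoclinic excursions are central in the recent work of Gogolev, Leguil and Rodriguez Hertz \cite{GLRH} and of Gogolev \cite{Go}. The coefficients $\sA_1,\sB_1$ below are versions of the templates of Tsujii and Zhang \cite{TZ}, and the resonant term is related to the Anosov cocycle of \cite{HK}.

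\section{Preliminaries}

\subsection{The orbit space}

We use the following facts from \cite{Ba95,Fe}. The space $\cO$ of orbits in the universal cover $\tilde N$ is a smooth plane and $\tilde N\to\cO$ is a principal $\R$-bundle. Hence $N$ is aspherical and $\Gamma$ is torsion-free. The group $\Gamma$ acts faithfully on $\cO$ and preserves two transverse foliations by lines, with tangent bundles $E^s$ and $E^u$. A stable leaf $x$ and an unstable leaf $y$ meet in at most one point $[x,y]$. By transitivity, the $\Gamma$-orbit of every leaf is dense. Equivariant objects on $\cO$ correspond to flow-invariant objects on $N$, and this is where we measure their size.

A closed orbit is encoded by a point $o\in\cO$ and the element $\gamma\in\Gamma$ which fixes $o$ and acts near $o$ as the Poincar\'e map. Since $\Lin(\phi)$ is closed under taking duals, it does not matter that $\gamma$ is the inverse of the usual deck transformation. For the same reason, reversing the flow preserves our spaces of spectra. It inverts $\gamma$ and exchanges stable and unstable objects, so each statement below has a \emph{reversed} version.

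A \emph{box} is a set $R=[I,J]$, where $I$ and $J$ are compact intervals of stable and unstable leaves such that each leaf in $I$ meets each leaf in $J$. We attach to it the semigroup
\[
\cS(R)=\{\delta\in\Gamma:\ \delta^{-1}I\subset\inte I,\ \ \delta J\subset\inte J\}.
\]
Each $\delta\in\cS(R)$ has a unique fixed point in $R$ and so encodes a closed orbit, also denoted by $\delta$.

\subsection{Regularity along leaves}

An object is \emph{$u$-smooth} if it is smooth along unstable leaves and all its leafwise derivatives, including the zeroth, are continuous. We define \emph{$s$-smooth} likewise. By Journ\'e's lemma \cite{Jo}, a function with both properties is smooth. The bundle $E^u$ is $u$-smooth and of class $C^1$ \cite{Ha}.

An equivariant $u$-smooth line bundle has a unique continuous invariant connection along the unstable leaves, and this connection is $u$-smooth. Indeed, pushing forward by $\phi_\tau$, $\tau\to\infty$, contracts $1$-forms on strong unstable leaves exponentially in every leafwise $C^k$ norm. For $E^u$ we obtain the usual complete affine structure on each unstable leaf. For $T\cO/E^u$ we obtain the linear holonomy of the foliation. It follows that the first derivatives of $E^u$, in all directions, are $u$-smooth.

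The next lemma adapts the bootstrap argument of \cite{LMM}.

\begin{Lemma}\label{lem:prop}
Let $\Sigma$ be a continuous invariant section of an equivariant $u$-smooth affine bundle. If $\Sigma$ is smooth along the local unstable leaf of one closed orbit, then it is $u$-smooth. In particular, if $E^s$ is smooth along such a leaf, then the weak stable foliation is smooth.
\end{Lemma}

\begin{proof}
Work on $N$ and subtract a $u$-smooth section from $\Sigma$. We obtain a bounded section $w$ of a vector bundle with $w=P_T\cdot(w\circ\phi_{-T})+Q_T$, where $P_T,Q_T$ are $u$-smooth. Fix $T$ so that $\phi_{-T}$ contracts strong unstable vectors. Let $W_0$ be the union of the unit strong unstable segments centred on the closed orbit and put $W_n=\phi_{nT}(W_0)$. By invariance $w$ is smooth along $W_n$. Let $M_n$ be the supremum on $W_n$ of its $k$-th strong unstable derivative. For large $k$, differentiating the equation gives $M_{n+1}\leqslant M_n/4$ plus terms of lower order. Interpolating these between $M_n$ and $\sup|w|$ yields $M_{n+1}\leqslant M_n/2+C$. Thus all leafwise derivatives of $w$ are bounded on the dense leaf $\bigcup W_n$, and $w$ is $u$-smooth by the Arzel\`a--Ascoli theorem.

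For the last claim, apply this to the affine bundle of lines transverse to $E^u$ and use Journ\'e's lemma.
\end{proof}

\subsection{Zariski density}

\begin{Lemma}\label{lem:zar}
Let $\rho$ be a linear representation of $\Gamma$ with Zariski closure $G$. Let $R=[I,J]$ be a box and let $I'\subset I$, $J'\subset J$ be open intervals. The elements $\delta$ with $\delta^{-1}I\subset I'$ and $\delta J\subset J'$ have Zariski dense image in $G$.
\end{Lemma}

\begin{proof}
For $z,z'\in\tilde N$, open neighbourhoods $U\ni z$, $U'\ni z'$ and $T>0$, put
\[
\Gamma(U,U',T)=\{\delta:\ \delta\phi_\tau(U)\cap U'\neq\emptyset\text{ for some }\tau\geqslant T\}.
\]
This set is non-empty by transitivity. The Zariski closure of its image stabilises as $U,U'$ shrink and $T$ grows; call the result $Z(z,z')$. The local product structure allows us to shadow two consecutive orbit segments by one, so
\[
Z(z',z'')\,Z(z,z')\subset Z(z,z'').
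\]
In particular $Z(z,z)$ is a Zariski closed semigroup, hence a group. For $z'$ near $z$, the sets $Z(z,z')$ and $Z(z',z)$ lie in this group and are stable under multiplication by it on one side. So they are equal to it and contain $1$. Since $\tilde N$ is connected, $1\in Z(z,z')$ for all $z,z'$. As $Z(z,\delta z)=\rho(\delta)Z(z,z)$, we get $Z(z,z)=G$, and then $Z(z,z')=G$ for all pairs.

Now take $z$ over an interior point of $[I',J]$ and $z'$ over an interior point of $[I,J']$. For small $U,U'$ and large $T$, hyperbolicity shows that every $\delta\in\Gamma(U,U',T)$ has the required properties.
\end{proof}

\section{Spectra near a closed orbit}\label{sec:dyn}

In this section $E^s$ and $E^u$ are invariantly oriented and $L$ is given by \eqref{eq:dyn}.

\subsection{The connection of a spectrum}

Let $\mathcal F\to\cO$ be the smooth line bundle whose fibre over an orbit is the space of solutions of $\dot w=fw$ along it. Put
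\[
\cL=\mathcal F\otimes|E^u|^{c_u}\otimes|E^s|^{-c_s}.
\]
For a closed orbit $(o,\gamma)$, the element $\gamma$ acts on $\cL_o$ by $e^{L(\gamma)}$. The identification $E^s\simeq T\cO/E^u$ makes $\cL$ a $u$-smooth bundle, and $E^u\simeq T\cO/E^s$ makes it $s$-smooth. The two leafwise connections add up to a continuous invariant connection $\nabla$ on the $C^1$ bundle $\cL$. If $\nabla$ has trivial holonomy around all small boxes, then $\cL$ has a global parallel section. The group $\Gamma$ rescales it by a character, and so $L$ is homological.

Fix a closed orbit $(o,\gamma)$ with multipliers $\lambda>1>\mu>0$. Call it \emph{resonant} if $\lambda^j\mu^k=1$ for some coprime $j,k\geqslant1$. By the Sternberg--Chen theorem \cite[\S6.6]{KH}, there are smooth coordinates $(s,t)$ centred at $o$ in which
\begin{equation}\label{eq:normal}
\gamma(s,t)=\big(\lambda s\,\theta_1(s^jt^k),\ \mu t\,\theta_2(s^jt^k)\big),\qquad\theta_i(0)=1,
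\end{equation}
and in which $\gamma$ is linear in the non-resonant case. Let $E^u$ and $E^s$ be spanned by $\partial_s+p\,\partial_t$ and $q\,\partial_s+\partial_t$. The axes are leaves. Along each of them $\gamma$ multiplies the coordinate frames of the tangent and normal bundles by constants, so these frames are parallel. In particular $s$ and $t$ are affine coordinates on the axes, and
\begin{equation}\label{eq:axes}
p=\partial_tp=0\ \text{ on }\{t=0\},\qquad q=\partial_sq=0\ \text{ on }\{s=0\}.
\end{equation}

Label the stable leaf through $(x,0)$ by $x$ and the unstable leaf through $(0,y)$ by $y$. Fix a small box $R=[I,J]$ with $o$ in its interior, and write $\cS=\cS(R)$. The leaves are graphs
\[
s=\sQ(x,t)\sim x+\sum_{k\geqslant1}q_k(x)t^k,\qquad t=\sP(y,s)\sim y+\sum_{k\geqslant1}p_k(y)s^k .
\]
We abbreviate $x_n=\lambda^{-n}x$ and $y_n=\mu^ny$. For $\delta\in\cS$ we put $x_\delta=\delta^{-1}0\in I$ and $y_\delta=\delta0\in J$.

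Choose a smooth frame $w$ of $\mathcal F$ which is parallel along both axes, and set
\begin{align*}
\ve^u&=w\otimes|\partial_s+p\partial_t|^{c_u}\otimes|\partial_t\bmod E^u|^{-c_s},\\
\ve^s&=w\otimes|\partial_s\bmod E^s|^{c_u}\otimes|q\partial_s+\partial_t|^{-c_s}.
\end{align*}
These frames are $u$-smooth and $s$-smooth respectively. They are parallel along the axes, and $\ve^u=(1-pq)^{c_u+c_s}\ve^s$. Define
\[
\sA(x,t)=\sA_1(x)t+\cdots,\qquad \sB(y,s)=\sB_1(y)s+\cdots
\]
by requiring that $\ve:=e^{\sA}\ve^s$ be parallel along the stable leaves and $e^{\sB}\ve^u$ along the unstable leaves. Note that $\sA(0,\cdot)=\sB(0,\cdot)=0$. The logarithm of the holonomy of $\nabla$ around the box with corners $o$ and $[x,y]=(s,t)$ is
\begin{equation}\label{eq:K}
K(x,y)=\sB(y,s)-\sA(x,t)+(c_u+c_s)\log(1-pq).
\end{equation}
Thus $e^K\ve$ is parallel along unstable leaves, $K$ vanishes on the axes, and $K(\lambda^{-1}x,y)=K(x,\mu y)$.

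\begin{Lemma}\label{lem:ell}
For $\delta\in\cS$ the limit $\ell(\delta)=\lim_{n\to\infty}\big(L(\gamma^n\delta)-nL(\gamma)\big)$ exists, and
\begin{equation}\label{eq:ell}
\ell(\delta_1\delta_2)=\ell(\delta_1)+\ell(\delta_2)+K(x_{\delta_1},y_{\delta_2}).
\end{equation}
If $L=\chi^u$, then $e^{-\ell(\delta)}$ is the derivative at $0$ of $\delta^{-1}:I\to I$.
\end{Lemma}

\begin{proof}
For $z=[x,y]$ with $x\in\delta^{-1}I$, write $\delta\ve(z)=e^{c_\delta}\ve(\delta z)$. As $\ve$ is parallel along stable leaves, $c_\delta$ is a continuous function of $x$ alone. We have $c_\gamma=L(\gamma)$ and $c_{\delta_1\delta_2}(x)=c_{\delta_1}(\delta_2x)+c_{\delta_2}(x)$. Hence $L(\gamma^n\delta)-nL(\gamma)$ is the value of $c_\delta$ at the fixed point of $\delta^{-1}\gamma^{-n}$ in $I$. This point tends to $x_\delta$, so $\ell(\delta)=c_\delta(x_\delta)$. Since $\delta$ maps the parallel section $\ve$ on the $s$-axis to a parallel section on the leaf $y_\delta$,
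\[
c_\delta(\delta^{-1}x)=\ell(\delta)+K(x,y_\delta).
\]
Evaluating the cocycle identity at $x_{\delta_1\delta_2}=\delta_2^{-1}x_{\delta_1}$ gives \eqref{eq:ell}. For $L=\chi^u$ we have $\ve=|\partial_x|$ and so $c_\delta=\log\delta'$.
\end{proof}

\subsection{The leading term}

\begin{Lemma}\label{lem:flat}
Suppose $\sA_1$ is smooth. Then $\partial_xK$ exists and is continuous. If moreover $\partial_xK(0,\cdot)\equiv0$, then $L$ is homological.
\end{Lemma}

\begin{proof}
A frame like $\ve^u$ can be defined in any suitable chart, and two such frames differ by a smooth function of $(s,t,p)$. As $dp$ is $u$-smooth, the connections on $\cL$ are the sections of an equivariant $u$-smooth affine bundle. By \eqref{eq:axes}, the connection form $\vartheta$ of $\nabla$ in the frame $\ve^u$ equals $-\sA_1(x)\,dt$ at $(x,0)$. Lemma~\ref{lem:prop} shows that $\vartheta$ is $u$-smooth in every chart.

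In the $C^1$ coordinates $(x,y)$ of any small box we have $\partial_y=(1-pq)^{-1}\partial_y\sP\cdot(q\partial_s+\partial_t)$. Here $\partial_y\sP$ is the linear holonomy, which is $u$-smooth. So $\vartheta(\partial_y)$ has a continuous $x$-derivative. Writing the holonomy around a box as the integral of $\vartheta$ over its boundary, we see that it is continuously differentiable with respect to the position of a stable side.

This derivative depends only on that stable side, and it is continuous, equivariant and additive under subdivision of the side. If $\partial_xK(0,\cdot)\equiv0$, it vanishes on all segments of the stable leaf of $o$. By density it vanishes on all stable segments, and all boxes have trivial holonomy.
\end{proof}

\begin{Lemma}\label{lem:lead}
If $L$ is not homological, there are $r>0$, $c\in\R$ and continuous functions $\mathsf a,\mathsf b$ such that for all $(x,y)\in I\times J$
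\[
K(x_n,y_n)=e^{-2rn}\big(c\,n\,xy+\mathsf a(x)y+x\,\mathsf b(y)+o(1)\big),
\]
and such that $c\neq0$ or $\mathsf a(x)y+x\,\mathsf b(y)\not\equiv0$.
\end{Lemma}

\begin{proof}
Reversing the flow if necessary, assume $\lambda\mu\leqslant1$. By \eqref{eq:axes}, the point $[x_n,y_n]$ has coordinates $s=x_n(1+O(\mu^n))$ and $t=y_n(1+O(\lambda^{-n}))$, and $pq=o(\lambda^{-n}\mu^n)$ there. The functions $\partial_t^2\sA$ and $\partial_s^2\sB$ are continuous and vanish at $o$. So \eqref{eq:K} gives
\begin{equation}\label{eq:K1}
K(x_n,y_n)=\sB_1(y_n)s-\sA_1(x_n)t+o(\lambda^{-2n}).
\end{equation}

Write $D\gamma=(d_{ij})$. The logarithm of the factor by which $\gamma$ multiplies $\ve^s$ is a smooth function minus $(c_u+c_s)\log(d_{21}q+d_{22})$. By \eqref{eq:normal}, $d_{21}=O(t^2)$. So this logarithm is $c_0(s,t)+O(t^2)$, where $c_0$ is smooth and equal to $L(\gamma)$ on both axes. Now differentiate $\gamma\ve=e^{L(\gamma)}\ve$ along the stable leaf at $(x,0)$, and argue likewise for $\sB$. We find
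\[
\mu\sA_1(\lambda x)=\sA_1(x)+k_1(x),\qquad \lambda\sB_1(\mu y)=\sB_1(y)+k_2(y),
\]
with $k_i$ smooth and $k_i(0)=0$. Therefore
\begin{equation}\label{eq:sums}
\mu^{-n}\sA_1(x_n)=\sA_1(x)-\sum_{i=1}^n\mu^{-i}k_1(\lambda^{-i}x),\qquad
\lambda^n\sB_1(y_n)=\sB_1(y)+\sum_{i=0}^{n-1}\lambda^ik_2(\mu^iy).
\end{equation}

Suppose $\lambda\mu<1$. Then $\sA_1(x_n)=O(\lambda^{-n})$, while $\lambda^n\sB_1(y_n)$ converges to a function $\mathsf b(y)$ which differs from $\sB_1$ by a smooth function. By \eqref{eq:K1}, $K(x_n,y_n)=\lambda^{-2n}(x\,\mathsf b(y)+o(1))$, and we are done unless $\mathsf b\equiv0$. In that case $\sB_1$ is smooth. The reversed Lemma~\ref{lem:flat} shows that $\mathsf a=\partial_yK(\cdot,0)$ exists and is not identically zero, and then
\[
K(x_n,y_n)=K(x,\mu^{2n}y)=\mu^{2n}(\mathsf a(x)y+o(1)).
\]

Suppose $\lambda\mu=1$. After subtracting $nk_1'(0)x$ and $nk_2'(0)y$, the two sums in \eqref{eq:sums} converge to smooth functions. We obtain the stated formula with $e^r=\lambda$ and with $\mathsf a+\sA_1$ smooth. If $c=0$ and $\mathsf a(x)y+x\,\mathsf b(y)\equiv0$, then $\mathsf a$ is linear, so $\sA_1$ is smooth. Also $K(\lambda^{-2n}x,y)=o(\lambda^{-2n})$, so $L$ is homological by Lemma~\ref{lem:flat}.
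\end{proof}

\subsection{Stable holonomy in affine coordinates}

Let $S(y,s)=s+S_2(y)s^2+\cdots$ be the normalised affine coordinate on the unstable leaf $y$, and let $H(x,y)$ be its value at $[x,y]$. Then $H(0,y)=0$, and $\partial_xH(0,y)=1$ by \eqref{eq:axes}. As a function on $R$, $H$ is $u$-smooth.

\begin{Lemma}\label{lem:H}
Fix $(x,y)$. For every $C$, the sequence $H(x_n,y_n)$ agrees up to $O(e^{-Cn})$ with an element of the ring $\mathcal E=\R[n,\lambda^{-n},\mu^n]$. In the non-resonant case
\[
H(x_n,y_n)\sim\lambda^{-n}\sum_{j,k\geqslant0}\lambda^{-2jn}\mu^{2kn}H_{jk}(x,y),
\]
where
\begin{equation}\label{eq:Hjk}
H_{10}=x^2S_2(y),\qquad H_{01}=q_1(x)\,y,\qquad H_{11}=x\,q_1(x)\big(p_1(y)+2yS_2(y)\big).
\end{equation}
If in addition $q_1\equiv0$, then $H_{jk}\equiv0$ for all $k\geqslant1$.
\end{Lemma}

\begin{proof}
In the non-resonant case write $[x_n,y_n]=(\lambda^{-n}s',\mu^nt')$, and put $\epsilon_1=\lambda^{-2n}$ and $\epsilon_2=\mu^{2n}$. Since $\gamma$ is linear,
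\[
s'=\sQ(x,\epsilon_2t'),\qquad t'=\sP(y,\epsilon_1s'),\qquad \lambda^nH(x_n,y_n)=S(y,\epsilon_1s')/\epsilon_1 .
\]
By the implicit function theorem the last expression is a smooth function of $(\epsilon_1,\epsilon_2)$ near $0$, and the expansion is its Taylor series. Modulo $\epsilon_1^2$ and $\epsilon_2^2$ we have $s'=x+\epsilon_2q_1y+\epsilon_1\epsilon_2q_1p_1x$, which gives \eqref{eq:Hjk}.

If $q_1\equiv0$, then $E^s$ is smooth by Lemma~\ref{lem:prop}, so every $q_k$ is smooth. Now $q_k(\lambda^{-1}x)=\lambda^{-1}\mu^kq_k(x)$, and $\lambda^{-1}\mu^k$ is not an integer power of $\lambda$. So $q_k$ is flat at $0$, and then zero by the same relation. Thus $s'=x$ to infinite order.

In the resonant case write $\gamma=\gamma_0\gamma_1$ with $\gamma_0$ the linear part. The factors commute, and $\gamma_1^n$ multiplies $s$ and $t$ by functions of $s^jt^k$ whose Taylor coefficients are polynomials in $n$. If $c(\tau)=(\tau+\cdots,y+\cdots)$ parametrises the leaf $y$ affinely, then $\gamma^nc(\lambda^{-n}\tau)=(\tau+\cdots,y_n+\cdots)$ does the same for $y_n$. As $s^jt^k$ vanishes at $c(0)$, the Taylor coefficients of this curve lie in $\mathcal E$. Hence so do those of $\sP(y_n,\cdot)$ and $S(y_n,\cdot)$, and likewise those of $\sQ(x_n,\cdot)$. Finally, solve $s=\sQ(x_n,t)$, $t=\sP(y_n,s)$ by iteration from $(0,0)$. The iterates and the contraction constant are exponentially small in $n$, and Taylor remainders are uniform. So finitely many steps with Taylor polynomials give any required precision.
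\end{proof}

\section{Roots from spectra}\label{sec:roots}

\subsection{A generic closed orbit}

Let $L\in\Dyn(\phi)\cap\Lin(\phi)$. Replace the $\rho_i$ in \eqref{eq:lin} by their semisimplifications and let $\rho$ be their sum. Its Zariski closure $G$ is a real reductive group. In this section we pass to a finite regular cover of $N$ on which $G$ is Zariski connected and $E^s,E^u$ are oriented. This does not change $\cO$. A spectrum which becomes homological on the cover is homological, as one sees by averaging the cohomology class over the deck group.

We use a theorem of Prasad and Rapinchuk \cite[Theorem 2]{PR}: \emph{a Zariski dense subsemigroup of a connected semisimple real algebraic group contains a regular, $\R$-regular element whose powers are Zariski dense in a maximal torus.} By Lemma~\ref{lem:zar} it applies to the image in $\Ad G$ of the semigroup of any box. We obtain a closed orbit $(o,\gamma)$ such that $g=\rho(\gamma)$ has these properties in $\Ad G$, and we use the notation of Section~\ref{sec:dyn} for this orbit.

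Being $\R$-regular, $g$ determines a maximal split abelian subalgebra $\fa$, a system of positive restricted roots, and opposite maximal unipotent subgroups $U^\pm$. The centraliser $Z$ of $\fa$ is the product of $\exp\fa$ and a compact group. Each $h$ in the Zariski open set $U^-ZU^+$ factors uniquely as $h=v(h)z(h)u(h)$, and we let $\exp a(h)$ be the component of $z(h)$ in $\exp\fa$. Then $g\in Z$, and $a_0:=a(g)$ lies in the open Weyl chamber. No non-trivial character of the maximal torus of $\Ad G$ is trivial on $\Ad g$. This has two consequences:
\begin{itemize}
\item[(G1)] the numbers $\alpha(a_0)$, for $\alpha$ a simple restricted root, are linearly independent over $\mathbb Q$;
\item[(G2)] $\Ad g^2$ has simple complex eigenvalues on every restricted root space $\fg_\alpha$.
\end{itemize}
For (G1), note that $e^{2\alpha(a_0)}$ is the value at $g$ of the product of an absolute root over $\alpha$ with its conjugate. From now on, root means restricted root.

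Call $\delta\in\cS$ \emph{good} if $\rho(\delta)\in U^-ZU^+$, and write $u(\delta)$ for $u(\rho(\delta))$, and so on. By Lemma~\ref{lem:zar}, as $\delta$ ranges over the good elements, the points $x_\delta$ and $y_\delta$ are dense in $I$ and $J$, while $u(\delta)$ and $v(\delta)$ are Zariski dense in $U^+$ and $U^-$. This remains true if we impose any further non-empty Zariski open condition on $\rho(\delta)$.

\begin{Definition}
A spectrum in $\Dyn(\phi)$ is \emph{of type} $\omega\in\fa^*$ if its function $\ell$ from Lemma~\ref{lem:ell} satisfies $\ell(\delta)=\omega(a(\delta))$ for all good $\delta$.
\end{Definition}

\begin{Lemma}\label{lem:type}
The spectrum $L$ is of type $\omega$ for some $\omega\in\fa^*$.
\end{Lemma}

\begin{proof}
For $h\in U^-ZU^+$, the Jordan projection of $g^nh$ is $na_0+a(h)+o(1)$. This is because in each irreducible proximal representation the normalised powers of $g$ converge, up to sign, to the projection on the highest weight line; see \cite{Be97}. Hence \eqref{eq:lin} gives $\ell(\delta)=\psi(a(\delta))$ for good $\delta$, where
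\[
\psi=\sum_ic_i\max\{\nu:\ \nu\text{ a weight of }\rho_i\text{ which is maximal at }a_0\}.
\]
The function $\psi$ is Lipschitz, and $\psi(\,\cdot+\tau a_0)=\psi+\tau L(\gamma)$.

If $\delta_1,\delta_2$ are good, so is $\delta_1\gamma^n\delta_2$ for large $n$. Moreover $a(\delta_1\gamma^n\delta_2)-na_0\to a(\delta_1)+a(\delta_2)$, and $\ell(\delta_1\gamma^n\delta_2)-nL(\gamma)\to\ell(\delta_1)+\ell(\delta_2)$ by \eqref{eq:ell}. So the closure of $\{a(\delta)\}+\R a_0$ is a semigroup on which $\psi$ is additive. The restriction of $\psi$ extends to a Lipschitz homomorphism on the group generated by this semigroup. A Lipschitz homomorphism from a subgroup of $\fa$ to $\R$ is the restriction of a linear form.
\end{proof}

\subsection{Stable and unstable roots}

Write $u\in U^+$ and $v\in U^-$ as $\exp\sum u_\nu$ and $\exp\sum v_\nu$, with $u_\nu\in\fg_\nu$ and $v_\nu\in\fg_{-\nu}$ for positive roots $\nu$. We give both $u_\nu$ and $v_\nu$ the weight $\nu$. Modulo terms of degree two in $\log u$ or in $\log v$,
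\begin{equation}\label{eq:bilinear}
uv\equiv v\,\exp[\log u,\log v]\,u .
\end{equation}
Replacing a pair $(\delta_1,\delta_2)$ of good elements by $(\delta_1\gamma^n,\gamma^n\delta_2)$ replaces
\[
x=x_{\delta_1},\quad y=y_{\delta_2},\quad u=u(\delta_1),\quad v=v(\delta_2)
\]
by $x_n$, $y_n$, $g^{-n}ug^n$ and $g^nvg^{-n}$. We use these four letters in this sense below. The last two sequences tend to $1$, so $\delta_1\gamma^{2n}\delta_2$ is good for large $n$. A polynomial of total weight $\nu$ in $(u,v)$ becomes $e^{-n\nu(a_0)}$ times a trigonometric polynomial in $n$. We compare such expansions with those of Section~\ref{sec:dyn} by an elementary remark: if the difference of a polynomial and a trigonometric polynomial in $n$ tends to zero, then the two are equal and constant.

\begin{Definition}
A simple root $\alpha$ with $\dim\fg_\alpha=1$ is \emph{unstable} if, for some identification $\fg_\alpha\simeq\R$, we have $u(\delta)_\alpha=x_\delta$ for all good $\delta$. It is \emph{stable} if similarly $v(\delta)_\alpha=y_\delta$.
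\end{Definition}

Reversing the flow exchanges the two notions. Comparing $\delta$ with $\delta\gamma$ shows that an unstable root satisfies $\alpha(a_0)=\log\lambda$. By (G1) there is therefore at most one unstable root, and likewise at most one stable root.

\begin{Lemma}\label{lem:root}
If a spectrum of type $\omega$ is not homological, there is a stable or unstable root $\alpha$ with $\omega(\alpha^\vee)\neq0$.
\end{Lemma}

\begin{proof}
By \eqref{eq:ell}, $K(x,y)=\omega(a(uv))$ whenever $\delta_1$, $\delta_2$ and $\delta_1\delta_2$ are good. The right-hand side is analytic near $(1,1)$ and invariant under conjugation by $Z$. So it is a sum of polynomials $\Phi_\nu$ having weight $\nu$ in $u$ and weight $\nu$ in $v$.

Let $\Theta$ be the set of simple roots with $\omega(\alpha^\vee)\neq0$. If $\nu$ is a sum of simple roots outside $\Theta$, then $\Phi_\nu$ can be computed in the semisimple subgroup which these roots generate, and hence vanishes. Lemma~\ref{lem:lead} thus shows that $\Theta\neq\emptyset$. Let $\alpha\in\Theta$ minimise $\alpha(a_0)$; it is unique by (G1). By \eqref{eq:bilinear}, $\Phi_\alpha$ is a non-zero multiple of the Killing pairing $\langle u_\alpha,v_\alpha\rangle$. Therefore
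\[
K(x_n,y_n)=c'\langle u_\alpha,\Ad(g^{2n})v_\alpha\rangle+o(e^{-2n\alpha(a_0)}),\qquad c'\neq0 .
\]
This leading term and that of Lemma~\ref{lem:lead} are each non-zero for some good pair. Hence $r=\alpha(a_0)$, $c=0$, and $e^{2rn}\langle u_\alpha,\Ad(g^{2n})v_\alpha\rangle$ is independent of $n$. By Zariski density $\Ad g^2$ is a scalar on $\fg_{-\alpha}$, so $\dim\fg_\alpha=1$ by (G2). We are left with
\[
c'\,u_\alpha v_\alpha=\mathsf a(x)y+x\,\mathsf b(y)
\]
for all good $\delta_1,\delta_2$. If $u_\alpha$, as a function of $\delta_1$, is not a multiple of $x$, apply a linear combination of evaluations in $\delta_1$ which kills $x$ but not $u_\alpha$. We find that $v_\alpha$ is a multiple of $y$.
\end{proof}

\subsection{The Dynkin diagram}

Let $\alpha$ be an unstable root and put $\sigma(u,v)=u(uv)_\alpha$. Near $(1,1)$ we have $\sigma=\sum_\nu\sigma_\nu$, where $\sigma_\nu$ has weight $\alpha+\nu$ in $u$ and weight $\nu$ in $v$, and $\sigma_0=u_\alpha$.

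\begin{Lemma}\label{lem:sigma}
The spectrum $\chi^u$ is of type $\alpha$. Whenever $\delta_1$, $\delta_2$ and $\delta_1\delta_2$ are good,
\begin{equation}\label{eq:Hsigma}
H(x,y)=\sigma(u,v).
\end{equation}
\end{Lemma}

\begin{proof}
We have $u(\delta_1\delta_2)=z(\delta_2)^{-1}u(uv)z(\delta_2)\,u(\delta_2)$. Taking $\alpha$-components, which is a homomorphism on $U^+$, gives
\[
\delta_2^{-1}x-x_{\delta_2}=\pm e^{-\alpha(a(\delta_2))}\sigma(u,v),
\]
with a sign depending only on $\delta_2$. Since $\delta_2^{-1}$ maps the leaf $y$ affinely to the $s$-axis, the left-hand side is $(\delta_2^{-1})'(0)H(x,y)$. Replace $\delta_1$ by $\delta_1\gamma^n$, with $x\neq0$. Then both $H$ and $\sigma$ are $x_n(1+o(1))$. So $(\delta_2^{-1})'(0)=e^{-\alpha(a(\delta_2))}$ and the sign is positive. Both claims follow, the first by Lemma~\ref{lem:ell}.
\end{proof}

\begin{Proposition}\label{prop:dynkin}
Let $\fg'$ be the simple ideal of the Lie algebra of $G$ which contains $\fg_\alpha$. One of the following holds.
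\begin{itemize}
\item[(i)] $\fg'\simeq\mathfrak{sl}(2,\R)$ and the weak stable foliation is smooth.
\item[(ii)] $\fg'\simeq\mathfrak{sl}(3,\R)$ and there is a smooth chart $D$ near $o$, with values in $\R\mathbb P^2$, in which the leaves are straight and their affine coordinates are projective coordinates. In this chart each $\delta\in\cS$ acts by $\pi\rho(\delta)$, where $\pi:G\to\mathrm{PGL}(3,\R)$ is the adjoint action on $\fg'$.
\end{itemize}
\end{Proposition}

\begin{proof}
Suppose first that $\alpha$ has no neighbour in the Dynkin diagram. As $\dim\fg_\alpha=1$, we have $\fg'\simeq\mathfrak{sl}(2,\R)$, and $\sigma=u_\alpha/(1+u_\alpha v_\alpha)$ after scaling $v_\alpha$. By \eqref{eq:Hsigma} and continuity, $1/H-1/x$ is a continuous function $c(y)$ of $y$ alone. Thus $x=H/(1-c(y)H)$ is $u$-smooth near $o$. Being constant along stable leaves, it is smooth by Journ\'e's lemma. So $E^s$ is smooth near $o$, and Lemma~\ref{lem:prop} gives (i).

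From now on $\alpha$ has a neighbour. By \eqref{eq:bilinear}, the part of $\sigma_\nu$ which is bilinear in $(\log u,\log v)$ is $[u_{\alpha+\nu},v_\nu]$. Bracketing with a generator of $\fg_{-\alpha}$ maps $\fg_{-\nu}$ to $\fg_{-\nu-\alpha}$ with maximal rank, by the representation theory of $\mathfrak{sl}_2$. Hence:
\begin{itemize}
\item[($*$)] the bilinear part of $\sigma_\nu$ is non-zero if $\nu$ and $\alpha+\nu$ are roots, and it is non-degenerate in $v_\nu$ if $\nu$ is a neighbour of $\alpha$.
\end{itemize}
By \eqref{eq:Hsigma}, $\sigma_\nu$ contributes to $H(x_n,y_n)$ at the rate $\lambda^{-n}e^{-2n\nu(a_0)}$. These rates are distinct by (G1), so we can compare with Lemma~\ref{lem:H} term by term.

\emph{Step 1: the neighbour is unique and stable.} Let $\beta$ be a neighbour. Then $\sigma_\beta\neq0$, so $\beta(a_0)$ is a rational combination of $\log\lambda=\alpha(a_0)$ and $\log\mu$. By (G1), the orbit is non-resonant and $\beta$ is the only neighbour. Moreover
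\[
\beta(a_0)=j\log\lambda-k\log\mu,\qquad j\geqslant0,\quad k\geqslant1,\quad H_{jk}\not\equiv0 .
\]
By Lemma~\ref{lem:H}, $q_1\not\equiv0$, that is, $H_{01}\not\equiv0$. Thus $\sigma_\nu\neq0$ for some $\nu$ with $\nu(a_0)=-\log\mu$. This $\nu$ is not a multiple of $\alpha$. It must then involve $\beta$, since otherwise $\sigma_\nu$ could be computed in a subgroup in which $\alpha$ is isolated, and would vanish. So $-\log\mu\geqslant\beta(a_0)$, which forces $(j,k)=(0,1)$ and $\nu=\beta$. We conclude that
\[
\sigma_\beta(u,v)=q_1(x)\,y .
\]
By Zariski density $\sigma_\beta$ is the product of a function of $u$ and a function of $v$. It is linear in $v_\beta$, so ($*$) gives $\dim\fg_\beta=1$. After scaling, $v_\beta=y$ and $q_1(x)=W(u)$ for a polynomial $W$ without constant term. In particular $\beta$ is stable.

\emph{Step 2: the diagram is $A_2$.} By \eqref{eq:Hjk},
\[
\sigma_{\alpha+\beta}(u,v)=H_{11}(x,y)=u_\alpha W(u)\cdot\big(p_1(y)+2yS_2(y)\big).
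\]
For fixed $\delta_2$ this holds on a Zariski dense set of $u$, hence for all $u\in U^+$. The right-hand side has no term linear in $\log u$. Varying $\delta_2$, we see that the bilinear part of $\sigma_{\alpha+\beta}$ vanishes. By ($*$), $2\alpha+\beta$ is not a root.

Now apply the reversed argument to the stable root $\beta$. It shows that $\alpha$ is the only neighbour of $\beta$ and that $\alpha+2\beta$ is not a root. So $\fg'$ has root system $A_2$ with multiplicity one, and $\fg'\simeq\mathfrak{sl}(3,\R)$.

\emph{Step 3: the chart.} Normalise $\pi$ so that $\pi(u)=(u_{ij})$ and $\pi(v)=(v_{ij})$ are upper and lower unitriangular, with $u_{12}=x$ and $v_{32}=y$. The first row of their product gives
\[
\sigma=\frac{x+u_{13}\,y}{1+x\,v_{21}+u_{13}v_{31}} .
\]
Comparing $\sigma_\alpha,\sigma_\beta,\sigma_{\alpha+\beta}$ with \eqref{eq:Hjk} yields
\[
v_{21}=-S_2(y),\qquad u_{13}=q_1(x),\qquad v_{21}y-v_{31}=p_1(y).
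\]
Consider the tangent lines to the leaves at the axes,
\[
\xi(x)=\{s=x+q_1(x)t\},\qquad\eta(y)=\{t=y+p_1(y)s\},
\]
and define $D([x,y])=\xi(x)\cap\eta(y)=(\hat s,\hat t\,)$. Then $\hat s=(x+q_1y)/(1-p_1q_1)$, and \eqref{eq:Hsigma} becomes
\[
H=\frac{\hat s}{1-S_2(y)\hat s}.
\]
By continuity this holds everywhere near $o$. So $\hat s$ and $\hat t=y+p_1(y)\hat s$ are $u$-smooth, and $D$ maps each unstable leaf projectively into a line. The definition of $D$ is symmetric, so the reversed argument gives the same for stable leaves. By Journ\'e's lemma $D$ is smooth. It is the identity on both axes, hence a chart near $o$.

Finally, use the homogeneous coordinates $(-s:1:t)$. For good $\delta$ put $h=\pi\rho(\delta)$. The first row of $h$ is proportional to $(1,x_\delta,q_1(x_\delta))$, and the last row of $h^{-1}$ to $(p_1(y_\delta),-y_\delta,1)$. This says that $\xi(x_\delta)=h^{-1}\xi(0)$ and $\eta(y_\delta)=h\eta(0)$. Applying this to products and using density, we get $\xi(\delta^{-1}x)=h^{-1}\xi(x)$ and $\eta(\delta y)=h\eta(y)$ for all $\delta\in\cS$, $x\in I$ and $y\in J$. Hence $D\circ\delta=h\circ D$.
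\end{proof}

\section{Proof of Theorems \ref{thm:A} and \ref{thm:B}}

\subsection{Convexity}

It remains to turn the chart into a global structure. On Seifert manifolds, transversely projective flows were classified by Barbot \cite{Ba03}. As we know nothing yet about the topology of $N$, we argue directly. Here $N$ and $\Gamma$ are again the original manifold and its fundamental group.

\begin{Proposition}\label{prop:hilbert}
In case \emph{(ii)} of Proposition~\ref{prop:dynkin}, $\phi$ is a Hilbert flow.
\end{Proposition}

\begin{proof}
\emph{Step 1: a projective structure on $\cO$.} Projective connections on $\cO$ are the sections of a smooth affine bundle modelled on
\[
S^3T^*\cO\otimes\Lambda^2T\cO\simeq\big((E^u)^{-2}\otimes E^s\big)\oplus(E^u)^{-1}\oplus(E^s)^{-1}\oplus\big(E^u\otimes(E^s)^{-2}\big).
\]
The flow contracts the first two summands and expands the other two. So there is a unique continuous $\Gamma$-invariant projective connection $\Pi$. For the same reason, at the fixed point of any $\delta\in\cS$ there is only one $\delta$-invariant value. Thus $\Pi$ agrees with the flat connection of the chart $D$ at such fixed points near $o$, and by Lemma~\ref{lem:zar} on a neighbourhood of $o$.

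By Lemma~\ref{lem:prop}, its reversed version and Journ\'e's lemma, $\Pi$ is smooth. On a dense open set it is flat, and the leaves are geodesics whose affine parameters are projective parameters. By continuity this holds everywhere. So $D$ extends to a local diffeomorphism $\cO\to\R\mathbb P^2$ which is equivariant for a representation $\varrho:\Gamma\to\mathrm{PGL}(3,\R)$. By Lemma~\ref{lem:zar}, $\varrho$ is Zariski dense.

The leaves are affinely complete, so $D$ maps each of them bijectively onto a line minus a point. This line and point form the \emph{flag} of the leaf, which depends continuously and equivariantly on the leaf. A stable and an unstable leaf which meet have transverse flags. The stable and unstable leaves of $o$ have the repelling and attracting flags of $\varrho(\gamma)=\operatorname{diag}(\lambda,1,\mu)$.

\emph{Step 2: a closed curve of flags.} Suppose that a sequence of stable leaves converges to two distinct leaves. These have the same flag, so they contain points $z\neq z'$ with $D(z)=D(z')$. Take disjoint neighbourhoods of $z$ and $z'$ which $D$ maps onto the same disc. Late leaves of the sequence cross both, contradicting the injectivity of $D$ on leaves. Hence the flow is $\R$-covered.

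Since $\varrho$ is Zariski dense, $\Gamma$ is not virtually solvable. By \cite{Ba95,Fe} the flow is therefore skew: both leaf spaces can be identified with $\R$ so that $x$ meets $y$ if and only if $y<x<y+1$.

We claim that the stable leaves $y$ and $y+1$ have the same flag as the unstable leaf $y$. By density and continuity it suffices to check this for the unstable leaf of $o$. By Lemma~\ref{lem:zar}, on each side of $o$ there is a stable leaf $x_\delta$ whose flag is transverse to the repelling flag of $\varrho(\gamma)$. The leaves $\gamma^nx_\delta$ converge to $y$ on one side and to $y+1$ on the other, and their flags converge to the attracting flag. This proves the claim. So the flags of the stable leaves define a continuous map on $\R/\mathbb Z$ which sends distinct points to transverse flags.

\emph{Step 3: the curve is convex.} As $E^s$ is $C^1$, the lines $\xi(x)$ of these flags form a $C^1$ simple closed curve $C$ in the dual plane. Its tangent at $\xi(x)$ is the pencil through the point of the flag of $x$. Indeed, this holds at the stable leaf of $o$ because $q_1'(0)=0$, and hence everywhere by density. By transversality, each tangent of $C$ meets $C$ only once.

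At some point, for instance where a short arc is farthest from its chord, $C$ lies locally on one side of its tangent. This tangent can be pushed off $C$, so $C$ lies in an affine chart. There every tangent has $C$ on one side, since $C$ minus a point is connected. Thus $C$ bounds a strictly convex domain $\Omega$. The point $D([x,y])$ is dual to the chord from $\xi(y)$ to $\xi(x)$. So $D$ identifies $\cO$, smoothly and equivariantly, with the universal cover of the space of oriented chords of $\Omega$.

\emph{Step 4: the orbit equivalence.} A Zariski dense subgroup of $\mathrm{PGL}(3,\R)$ is dense or discrete. As $\varrho(\Gamma)$ preserves $\Omega$, it is discrete. The group $\Gamma$ is torsion-free and acts faithfully on $\cO$, so it acts freely and properly on the universal cover $\tilde N'$ of $S\Omega$. The quotient $N'$ is homotopy equivalent to $N$ and hence closed. Let $\phi'$ be a smooth flow on $N'$ along the chords.

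Now $\tilde N$ and $\tilde N'$ are equivariant principal $\R$-bundles over $\cO$, and we conclude by the standard averaging argument. A partition of unity on $N$ gives a smooth equivariant map $\Psi:\tilde N\to\tilde N'$ over $\cO$. Write $\Psi(\phi_\tau z)=\phi'_{c(z,\tau)}\Psi(z)$. Since $\Psi$ is proper, there is $T$ with $c(z,T)\neq0$ for all $z$. Move $\Psi(z)$ along $\phi'$ by the time $T^{-1}\int_0^Tc(z,\tau)\,d\tau$. The new map has derivative $c(z,T)/T$ along the orbits, so it descends to a diffeomorphism $N\to N'$ taking orbits to orbits.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Lemmas~\ref{lem:type} and~\ref{lem:root} there is a stable or an unstable root. Apply Propositions~\ref{prop:dynkin} and~\ref{prop:hilbert} to $\phi$ or to its reverse.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $L\in\Dyn(\phi)\cap\Lin(\phi)$ be of type $\omega$, and let $\alpha^u$ and $\alpha^s$ be the unstable and stable roots, if they exist. Cartan matrices are invertible. So there are $b_u,b_s\in\R$ such that $\omega'=\omega-b_u\alpha^u-b_s\alpha^s$ vanishes on the corresponding coroots; here a term is omitted if its root does not exist. By Lemma~\ref{lem:sigma} and its reversed version, $L-b_u\chi^u-b_s\chi^s$ is of type $\omega'$. By Lemma~\ref{lem:root} it is homological. If $\alpha^u$ exists, then the weak stable foliation is smooth or $\phi$ is a Hilbert flow, and similarly for $\alpha^s$. This proves one inclusion.

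Conversely, for a Hilbert flow $\chi^u$ and $\chi^s$ are the two logarithmic eigenvalue gaps of $\varrho$. If the weak stable foliation is smooth, then it is transversely projective by a theorem of Ghys \cite[\S4]{Gh93}. Its holonomy $\varrho$ takes values in $\mathrm{PGL}(2,\R)$, and $\chi^u(\gamma)=\log r(\Ad\varrho(\gamma))$. It is enough to have such a representation on a finite regular cover, since we can induce it to $\Gamma$.
\end{proof}

\section{Examples}

\subsection{Hyperbolic manifolds and Hitchin representations}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
(i) Suppose there is a non-homological relation. A Hilbert flow lives on a manifold finitely covered by a circle bundle. A smooth weak foliation is transversely projective \cite{Gh93}. By \cite{Ba95}, the flow is then orbit equivalent, up to finite covers, to a geodesic flow or a suspension. The last part of Theorem~\ref{thm:A} shows that $\Gamma$ is not virtually solvable, which excludes suspensions.

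(ii) An Anosov flow on $SM$ is orbit equivalent to a geodesic flow \cite{Gh84}. So it is transitive and has closed orbits in opposite homology classes, and no positive spectrum is homological. By the classification of Guichard and Sambarino \cite{Sa}, the Zariski closure of the irreducible representation $\rho$ has Lie algebra $\mathfrak{sl}(d,\R)$, $\mathfrak{sp}(d,\R)$, $\mathfrak{so}(k,k+1)$ with $d=2k+1$, or split $\mathfrak g_2$. For $d\geqslant4$ each of these is excluded by Theorem~\ref{thm:A}.
\end{proof}

\subsection{Vortex thermostats}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Rescale unit vectors so that all the flows $\phi^\epsilon$ live on the same root $N=SM^{1/n}$. They are Anosov by \cite{MP}. Hence they are orbit equivalent to the lifted hyperbolic geodesic flow $\phi^0$, and each closed orbit can be continued to all $\epsilon\in\R$.

The metric $g_\epsilon$ is real-analytic jointly in $\epsilon$ and the point. Indeed, by the implicit function theorem its conformal factor extends holomorphically in $\epsilon$, and it then solves an analytic elliptic system on the product of $M$ with a disc. So the exponents $\chi^{u}_\epsilon(\gamma)$ and $\chi^{s}_\epsilon(\gamma)$ are real-analytic in $\epsilon$.

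Put $b=\Re A$, as a function on $N$. By \cite[\S3.4 and \S5.2]{MP} we have $\chi^u_\epsilon-\chi^s_\epsilon=m\epsilon\int_\gamma b$ and $\chi^u_\epsilon=\int_\gamma(h+\epsilon b)$, where $h$ is the positive periodic solution of
\[
\dot h+h^2+(2-m)\epsilon\,b\,h-1=0 .
\]
The period changes only to second order, because $g_\epsilon=g_0+O(\epsilon^2)$ and geodesics are critical for length. Differentiating at $\epsilon=0$, where $h=1$, gives
\begin{equation}\label{eq:var}
\partial_\epsilon\chi^u_\epsilon(\gamma)\big|_{\epsilon=0}=-\partial_\epsilon\chi^s_\epsilon(\gamma)\big|_{\epsilon=0}=\frac m2\int_\gamma b .
\end{equation}

Suppose that the exceptional parameters have a finite accumulation point, and apply Theorem~\ref{thm:A} to each of them. On the circle bundle $N$, a smooth weak foliation is smoothly conjugate to the lift of that of a hyperbolic metric on $M$ \cite[\S\S4--5]{Gh93}. The holonomy of a Hilbert flow factors through that of a convex projective structure on $M$, which is Hitchin \cite{CG}. So one of the pairs
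\[
(\chi^u_\epsilon,\chi^u_\epsilon),\qquad(\chi^s_\epsilon,\chi^s_\epsilon),\qquad(\chi^u_\epsilon,\chi^s_\epsilon)
\]
is the pair of logarithmic eigenvalue gaps of a Hitchin representation $\pi_1(M)\to\mathrm{SL}(3,\R)$. The same pair works for a set of parameters with an accumulation point.

For $1\neq c\in\pi_1(M)$, evaluate this pair on a closed orbit over $c^n$ and divide by $n$. By analyticity the result is independent of the choice of orbit, for every $\epsilon$. Let $T_\epsilon(c)$ be the trace of the positive diagonal matrix in $\mathrm{SL}(3,\R)$ with these gaps, and let $T_\epsilon(1)=3$. Again by analyticity, for every $\epsilon$ these numbers satisfy all polynomial relations between the trace functions on the $\mathrm{SL}_3$ character variety. Traces generate its coordinate ring. So $T_\epsilon$ is a real-analytic curve of real points of that variety through the Fuchsian character $T_0$. This is a smooth point, and the curve lies in the Hitchin component for small $\epsilon$.

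By the Gardiner formula of Labourie and Wentworth \cite{LW}, the derivative of an eigenvalue gap along such a curve is $\int_\gamma\Re(A_2+A_3)$, for holomorphic differentials $A_2,A_3$ of degrees $2$ and $3$ which do not depend on $\gamma$. By \eqref{eq:var} and the smooth Liv\v sic theorem \cite{LMM}, after rescaling them,
\[
b-\Re A_2-\Re A_3=Xw,\qquad w\in C^\infty(N).
\]
The Casimir operator $\mathcal C=X^2+[V,X]^2-V^2$ of $g_0$ commutes with $X$ and acts on holomorphic differentials of degree $k$ by $k(k-1)$. Since $m>1$ and $m\neq2,3$, applying $(\mathcal C-2)(\mathcal C-6)$ shows that $b$ is a smooth coboundary. But $A$ and $\bar A$ are extremal weight vectors in two inequivalent discrete series representations of the universal cover of $\mathrm{SL}(2,\R)$, so
\[
\langle b\circ\phi^0_\tau,b\rangle_{L^2}=\|b\|^2_{L^2}\cosh(\tau/2)^{-2m}>0 .
\]
Hence $\int_0^Tb\circ\phi^0_\tau\,d\tau$ is unbounded in $L^2$ as $T\to\infty$, a contradiction.
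\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba95} T.~Barbot, Caract\'erisation des flots d'Anosov en dimension 3 par leurs feuilletages faibles, \emph{Ergodic Theory Dynam. Systems} \textbf{15} (1995), 247--270.

\bibitem{Ba03} T.~Barbot, Feuilletages transversalement projectifs sur les vari\'et\'es de Seifert, \emph{Ann. Inst. Fourier} \textbf{53} (2003), 1551--1613.

\bibitem{Be97} Y.~Benoist, Propri\'et\'es asymptotiques des groupes lin\'eaires, \emph{Geom. Funct. Anal.} \textbf{7} (1997), 1--47.

\bibitem{Be04} Y.~Benoist, Convexes divisibles I, in \emph{Algebraic groups and arithmetic}, Tata Inst. Fund. Res., Mumbai, 2004, 339--374.

\bibitem{BPS} J.~Bochi, R.~Potrie, A.~Sambarino, Anosov representations and dominated splittings, \emph{J. Eur. Math. Soc.} \textbf{21} (2019), 3343--3414.

\bibitem{Ca} E.~Cawley, The Teichm\"uller space of an Anosov diffeomorphism of $T^2$, \emph{Invent. Math.} \textbf{112} (1993), 351--376.

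\bibitem{CP} M.~Ceki\'c, G.~P.~Paternain, Quasi-Fuchsian flows and the coupled vortex equations, arXiv:2501.10591.

\bibitem{CG} S.~Choi, W.~Goldman, Convex real projective structures on closed surfaces are closed, \emph{Proc. Amer. Math. Soc.} \textbf{118} (1993), 657--661.

\bibitem{Fe} S.~Fenley, Anosov flows in 3-manifolds, \emph{Ann. of Math.} \textbf{139} (1994), 79--115.

\bibitem{Gh84} \'E.~Ghys, Flots d'Anosov sur les 3-vari\'et\'es fibr\'ees en cercles, \emph{Ergodic Theory Dynam. Systems} \textbf{4} (1984), 67--80.

\bibitem{Gh92} \'E.~Ghys, D\'eformations de flots d'Anosov et de groupes fuchsiens, \emph{Ann. Inst. Fourier} \textbf{42} (1992), 209--247.

\bibitem{Gh93} \'E.~Ghys, Rigidit\'e diff\'erentiable des groupes fuchsiens, \emph{Publ. Math. IH\'ES} \textbf{78} (1993), 163--185.

\bibitem{Go} A.~Gogolev, Higher-order asymptotic formulae for periodic orbits of 3-dimensional volume-preserving Anosov flows and the Foulon conjecture, arXiv:2610.31823.

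\bibitem{GLRH} A.~Gogolev, M.~Leguil, F.~Rodriguez Hertz, Smooth rigidity for 3-dimensional dissipative Anosov flows, arXiv:2510.23872.

\bibitem{GS} R.~Gu, Y.~Shi, The Teichm\"uller space of a 3-dimensional Anosov flow, arXiv:2602.04249.

\bibitem{Ha} B.~Hasselblatt, Regularity of the Anosov splitting and of horospheric foliations, \emph{Ergodic Theory Dynam. Systems} \textbf{14} (1994), 645--666.

\bibitem{HK} S.~Hurder, A.~Katok, Differentiability, rigidity and Godbillon--Vey classes for Anosov flows, \emph{Publ. Math. IH\'ES} \textbf{72} (1990), 5--61.

\bibitem{Jo} J.-L.~Journ\'e, A regularity lemma for functions of several variables, \emph{Rev. Mat. Iberoamericana} \textbf{4} (1988), 187--193.

\bibitem{KH} A.~Katok, B.~Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

\bibitem{La06} F.~Labourie, Anosov flows, surface groups and curves in projective space, \emph{Invent. Math.} \textbf{165} (2006), 51--114.

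\bibitem{La07} F.~Labourie, Flat projective structures on surfaces and cubic holomorphic differentials, \emph{Pure Appl. Math. Q.} \textbf{3} (2007), 1057--1099.

\bibitem{LW} F.~Labourie, R.~Wentworth, Variations along the Fuchsian locus, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{51} (2018), 487--547.

\bibitem{LMM} R.~de la Llave, J.~M.~Marco, R.~Moriy\'on, Canonical perturbation theory of Anosov systems and regularity results for the Liv\v sic cohomology equation, \emph{Ann. of Math.} \textbf{123} (1986), 537--611.

\bibitem{Lo} J.~Loftin, Affine spheres and convex $\mathbb{RP}^n$-manifolds, \emph{Amer. J. Math.} \textbf{123} (2001), 255--274.

\bibitem{MP19} T.~Mettler, G.~P.~Paternain, Holomorphic differentials, thermostats and Anosov flows, \emph{Math. Ann.} \textbf{373} (2019), 553--580.

\bibitem{MP} T.~Mettler, G.~P.~Paternain, Vortices over Riemann surfaces and dominated splittings, \emph{Ergodic Theory Dynam. Systems} \textbf{42} (2022), 1781--1806.

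\bibitem{Ot} J.-P.~Otal, Sur la g\'eom\'etrie symplectique de l'espace des g\'eod\'esiques d'une vari\'et\'e \`a courbure n\'egative, \emph{Rev. Mat. Iberoamericana} \textbf{8} (1992), 441--456.

\bibitem{PS} R.~Potrie, A.~Sambarino, Eigenvalues and entropy of a Hitchin representation, \emph{Invent. Math.} \textbf{209} (2017), 885--925.

\bibitem{PR} G.~Prasad, A.~S.~Rapinchuk, Existence of irreducible $\R$-regular elements in Zariski-dense subgroups, \emph{Math. Res. Lett.} \textbf{10} (2003), 21--32.

\bibitem{Sa} A.~Sambarino, Infinitesimal Zariski closures of positive representations, \emph{J. Differential Geom.} \textbf{128} (2024), 861--901.

\bibitem{TZ} M.~Tsujii, Z.~Zhang, Smooth mixing Anosov flows in dimension three are exponentially mixing, \emph{Ann. of Math.} \textbf{197} (2023), 65--158.

\end{thebibliography}

\end{document}
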